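\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cX}{{\cal X}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\qed}{\hfill$\Box$\medskip}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{defi}[theo]{Definition}

\begin{document}
\title{\bf Algebraic graphs with no cycle of a given even length,
and affine Kac--Moody algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the values of $k$ for which an algebraic construction in
characteristic zero can attain the Bondy--Simonovits bound $O(\nu^{1+1/k})$
on the number of edges of a graph with $\nu$ vertices and no cycle of length
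$2k$. They are $k=2,3,5$. No assumption is made about shorter cycles, codegrees
or symmetry.

If $k$ is odd, an extremal graph may contain many cycles of length $2k-2$, as
Wenger's graph does for $k=5$. We show that this cannot happen for $k\geq 7$,
by reducing the question to the affine algebras $A_1^{(1)}$ and $A_2^{(2)}$.
It follows that the $C_{14}$--free graphs of Terlep and Williford have the least
possible dimension among algebraic graphs whose neighbourhoods are curves.
\end{abstract}

\section{Introduction}
Let a system of polynomial equations
\begin{equation}\label{adj}
\Psi_1(x,y)=\dots=\Psi_s(x,y)=0
\end{equation}
relate the points $x$ of a variety $\cX$ to the points $y$ of a variety $\cY$.
Its solutions form a variety $Z$ with two projections
\begin{equation}\label{fib}
\cX\longleftarrow Z\longrightarrow\cY ,
\end{equation}
and can be regarded as the edges of a bipartite graph. Taking the coordinates
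in finite fields $\F_q$ gives a sequence of finite graphs. Their density is
governed by the dimensions in (\ref{fib}), and their cycles by the solvability
of further polynomial equations.

Bondy and Simonovits \cite{BS} proved the assertion of Erd\H{o}s that a graph
with $\nu$ vertices and no cycle of length $2k$ has $O(\nu^{1+1/k})$ edges.
The exponent is known to be sharp only for $k=2,3,5$ (see \cite{FS}), and
in these cases it is attained by graphs of the form (\ref{adj}).
Blagojevi\'c, Bukh and Karasev \cite{BBK} asked which other forbidden graphs
admit constructions of this kind, and found obstructions for complete bipartite
graphs. We shall answer the question for all even cycles.

One source of examples is the generalised $(k+1)$--gons \cite{Be}, which have
no cycles of length $2k$ or less. Polygons with equal parameters are confined
to $k=2,3,5$ by the theorem of Feit and Higman \cite{FH}, and algebraic polygons
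in characteristic zero were classified by Kramer and Tent \cite{KT}. These
theorems use the exact axioms of a polygon. Dimension inequalities for
homogeneous algebraic graphs of large girth were considered by Shaska and
Ustimenko \cite{SU}.

The case $k=5$ shows that forbidding one length is a different matter from
requiring large girth. Wenger's graph \cite{We,Co} attains the exponent $6/5$
and has no $10$--cycles, but it has so many $8$--cycles that they survive in
every subgraph with a positive proportion of the edges \cite{CMP}.

The next odd case is $k=7$. Terlep and Williford \cite{TW} used rank two
Kac--Moody algebras to construct graphs with $2q^8$ vertices, $q^9$ edges and no
$14$--cycles (see also \cite{MLW}), improving the general construction of
\cite{LUW}. A similar graph with one coordinate fewer would attain the
Bondy--Simonovits exponent. The corresponding question for $k=4$ is Problem 1 of
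Lazebnik and Wang \cite{LaW}.

\begin{defi}
An algebraic graph over an algebraically closed field $K$ consists of a
constructible set $V\subset K^D$ and a symmetric constructible set
$E\subset V\times V$ disjoint from the diagonal. It has complexity at most $D$ if
$V$ and $E$ are Boolean combinations of at most $D$ equations of degree at most
$D$.
\end{defi}
Our main result is
\begin{theo}\label{main}
Let $k\geq2$. An algebraic graph in characteristic zero with $\dim V>0$ and no
cycle of length $2k$ satisfies
\begin{equation}\label{bound}
\dim E\leq\Big(1+\frac1k\Big)\dim V .
\end{equation}
There is such a graph with equality in {\em(\ref{bound})} if and only if
$k=2,3$ or $5$.
\end{theo}
In Section \ref{secglue} we shall show that equality forces the fibres of
(\ref{fib}) to be curves. In Sections \ref{secshort} and \ref{secswitch} we shall
analyse the large families of short cycles which an extremal graph can contain.
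Vector fields along the two families of curves define a nilpotent Lie algebra of
dimension $k+1$, the symbol of the graph. Let $\fl_a$ be the algebra with basis
$X,Y_0,\dots,Y_a$ whose only non--zero brackets are $[X,Y_i]=Y_{i+1}$, $i<a$. In
Sections \ref{secsymbol} and \ref{secaffine} we shall prove
\begin{theo}\label{symbol}
If equality holds in {\em(\ref{bound})}, then the symbol at a general edge is
$\fl_1$, $\fl_2$, $\fl_4$, or the positive part of the simple Lie algebra $G_2$.
\end{theo}
These are the symbols of the projective plane, the symplectic quadrangle,
Wenger's $C_{10}$--free graph, and the split Cayley hexagon. Most of the work
concerns odd $k\geq7$.

In Section \ref{secfinite} we shall return to finite graphs.
\begin{theo}\label{finite}
Let $k=4$ or $k\geq6$, and let $D\geq1$. There are constants $C$ and $p_0$ with
the following property. If an algebraic graph of complexity at most $D$ is defined
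over a field $\F_q$ of characteristic greater than $p_0$, and has no $2k$--cycle
over $\overline{\F}_q$, then its $\nu$ vertices with coordinates in $\F_q$ span at
most
\[
C\nu^{1+\frac1k-\frac1{kD}}
\]
edges. The same bound holds in all large characteristics for a graph defined by
integer polynomials which has no $2k$--cycle over $\F_p$ for a set of primes $p$
of density one.
\end{theo}
Thus a construction by integer polynomials with $2q^r$ vertices and $q^{r+1}$
edges, which avoids $2k$--cycles for all large primes $q$, has $r\geq k+1$ unless
$k=2,3,5$. The least value of $r$ is therefore $8$ for $C_{14}$, attained in
\cite{TW}, and $5$ for $C_8$, attained by the affine part of the hexagon.

Our results do not determine the Tur\'an number of $C_{2k}$. They also leave
aside constructions which work only in small characteristic, or only over
particular finite fields.

\section{Gluing cycles}\label{secglue}
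By the Lefschetz principle we can take $K=\C$. Until the end of Section
\ref{secaffine} we assume that the graph has no $2k$--cycle, and that
$k\dim E\geq(k+1)\dim V>0$.

Choose a smooth irreducible variety $\bar Z\subset E$ of dimension $\dim E$ whose
two projections are submersions onto smooth subvarieties of $V$. Let $Z$ be a small
ball about a general point of $\bar Z$. Its images $\cX$ and $\cY$ are disjoint, and
(\ref{fib}) is a bipartite subgraph. We shall say that its vertices have type $X$ or
$Y$. The neighbourhood $N(v)$ of a vertex in this subgraph is a connected manifold
whose dimension $d(v)$ depends only on the type. From
$\dim Z\leq\dim V+d(v)$ we get
\begin{equation}\label{dz}
\dim Z\leq(k+1)d(v).
\end{equation}
The walks $v_0,\dots,v_j$ with $v_0$ of a given type form a connected manifold $W_j$.
Let $e_j$ be the map which sends a walk to $(v_0,v_j)$. A walk {\em backtracks} if
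$v_{i-1}=v_{i+1}$ for some $i$, and is a {\em path} if its vertices are distinct. We
write $[p,q]$ for the arc $v_p,\dots,v_q$. The {\em prefix} of the walk is $[0,j-1]$
and its {\em suffix} is $[1,j]$.

A {\em family} of walks or cycles is parametrised holomorphically by a connected
manifold. We shall pass without comment to open subsets on which the maps in use
have constant rank. {\em General} means outside a countable union of proper analytic
subsets. An arc of length $i$ is {\em free} in a family if its positions fill an open
subset of $W_i$. A vertex {\em moves} when some other vertices are fixed if it is
non--constant on the corresponding subfamily through a general member. An arc in a
family of cycles is {\em loose} if every vertex outside it moves when the arc is
fixed.

\begin{lemma}\label{glue}
Let $I_1,\dots,I_r$ be loose arcs, of lengths $i_1,\dots,i_r\geq1$, in a family of
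$2m$--cycles. Repetitions are allowed, but consecutive arcs must have no common edge.
Then the graph has a cycle of length $2m+2\sum_l(m-i_l)$.
\end{lemma}
{\bf Proof.} Start with a general member $C_0$. Suppose that the cycle built so far
contains the arc $I_l$ of a general member $C_{l-1}$. Deform $C_{l-1}$ to a general
member $C_l$, keeping $I_l$ fixed. All other vertices of $C_l$ move, so they can be
made to avoid the cycle built so far. Replace $I_l$ by the complementary arc of $C_l$.
This adds $2(m-i_l)$ to the length, and the new cycle contains the arc $I_{l+1}$ of
$C_l$. \qed

\begin{lemma}\label{last}
Take a family of paths of length $j$, $2\leq j\leq k$, in which all interior vertices
move when the two ends are fixed. Then $v_j$ does not move when the prefix is fixed,
and $v_0$ does not move when the suffix is fixed.
\end{lemma}
{\bf Proof.} Pairs of nearby paths with the same ends form a family of $2j$--cycles.
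If $v_j$ moved, the prefixes of both paths would be loose. Using them alternately
$k-j$ times in Lemma \ref{glue} would give a $2k$--cycle. The second statement follows
by reversing the paths. \qed

\begin{lemma}\label{imm}
For $j\leq k$ the map $e_j$ is an immersion at a general walk. All neighbourhoods have
the same dimension $d$, and $\dim Z=(k+1)d$.
\end{lemma}
{\bf Proof.} Let $j\leq k$ be least such that $e_j$ has positive--dimensional general
fibres, for one of the two types. If an interior vertex were constant on these fibres,
one of the two arcs into which it divides the walk would contradict minimality. So all
interior vertices move. A general walk is a path, and we contradict Lemma \ref{last}.

Now $\dim W_k=\dim Z+\sum_{i=1}^{k-1}d(v_i)$, and the target of $e_k$ has dimension
$2\dim Z-d(v_0)-d(v_k)$. Hence $\sum_{i=0}^kd(v_i)\leq\dim Z$, and (\ref{dz}) gives the
rest. \qed

Since $\dim V\geq\dim\cX=kd$, this already establishes (\ref{bound}). It also shows
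that $e_k$ is a map between manifolds of equal dimension, so its critical set is a
hypersurface.

\begin{defi}
A regulus family of length $j$, $2\leq j\leq k$, is a family of paths forming a locally
closed hypersurface in $W_j$, in which all interior vertices move when the two ends are
fixed.
\end{defi}
If such a family exists, Lemma \ref{last} shows that $d=1$, and that its prefix and
suffix are free. By Lemma \ref{imm} its members with given ends then form a curve, which
is locally parametrised by either of $v_1$ and $v_{j-1}$.

A {\em half} of a $2j$--cycle is an arc of length $j$.
\begin{lemma}\label{crit}
Let $\Sigma$ be a component of the critical set of $e_k$ whose general walk does not
backtrack. Near a general point of $\Sigma$ one of the following holds.
\begin{itemize}
\item[(A)] $\Sigma$ is defined by the condition that some arc $[p,q]$ belongs to a
regulus family.
\item[(B)] Neither the prefix nor the suffix is free on $\Sigma$, and for some $j\leq k$
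there is a family of $2j$--cycles with a free half.
\end{itemize}
Moreover $d=1$.
\end{lemma}
{\bf Proof.} For even $l$ with $4\leq l\leq k$, the ends of a general walk of length
$l-1$ are not adjacent, by Lemma \ref{imm}. So the condition $v_i=v_{i+l}$ has
codimension at least $d+1$, and a general walk in $\Sigma$ is a path.

Suppose that $e_k|_\Sigma$ has positive--dimensional fibres. Choose $p$ and $q\geq p+2$
so that $v_p$ and $v_q$ are constant on the fibres and the vertices between them move.
The arcs $[p,q]$ form a set of codimension at most one in $W_{q-p}$, which is not open by
Lemma \ref{imm}. This is (A).

Otherwise $e_k$ has the local form $(w_1^r,w_2,w_3,\dots)$ with $r\geq2$. There is then a
non--trivial local automorphism $\sigma$ which preserves $e_k$ and fixes $\Sigma$
pointwise. Choose $p$ and $q\geq p+2$ so that $\sigma$ preserves $v_p$ and $v_q$ and
changes every vertex between them. The arc $[p,q]$ and its image form a family of cycles
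with free halves. The arc $[p,q]$ is not free on $\Sigma$, as $e_{q-p}$ is not locally
injective there.

Assume that the suffix is free on $\Sigma$, so that $p=0$. Fix a general suffix and vary
$v_0$. This subfamily meets $\Sigma$. For $0<i<q$, the $i$th vertex of the image walk
equals the fixed vertex $v_i$ on $\Sigma$ and differs from it in general, so it moves.
Thus $[1,q]$ is loose. By symmetry so is the corresponding arc of the other half, and
Lemma \ref{glue} gives a $2k$--cycle. The same argument applies to the prefix, and (B)
follows.

Finally, the walks with $v_0=v_2$ are critical, so they lie in a component $\Sigma$ with
free suffix. If $d>1$, then backtracking has codimension greater than one, and $\Sigma$
satisfies (A) or (B). Both are impossible. \qed

From now on $\dim\cX=\dim\cY=k$ and $\dim W_j=k+j$. The map $e_2$ fails to be an immersion
at $w,v,w'$ exactly when the curves $N(w)$ and $N(w')$ are tangent at $v$. So by Lemma
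\ref{imm} the tangent line to $N(w)$ at $v$ varies with $w$. We shrink $Z$ about a general
point so that this line determines $w\in N(v)$. There are then no regulus families of
length two.

\subsection{Example}\label{example}
We recall Wenger's graph in the form given in \cite{Co}. Let $\cX=K^k$, let $\cY$ consist
of the affine lines with directions $(1,\theta,\dots,\theta^{k-1})$, and let $Z$ be the
incidence relation. Then $\dim V=k$ and $\dim E=k+1$. A $2k$--cycle is a closed polygon
with $k$ sides. Any $k$ distinct directions are independent, so every direction in the
polygon occurs at least twice, while consecutive sides have different directions. This is
impossible for $k=2,3,5$, which gives the existence statement in Theorem \ref{main}.

For $k=5$ the paths which join two parallel lines through a common transversal form a
regulus family of length four.

\section{Short cycles}\label{secshort}
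We shall say that the graph has {\em many short cycles} if, for some $j\leq k$, it has a
family of $2j$--cycles with a free half. A regulus family of length $j$ gives such a family.
Indeed, if $v$ and $v'$ are two of its paths with the same ends, then the half
$v_1',v_0,\dots,v_{j-1}$ is free. So Lemma \ref{crit} shows that
\begin{equation}\label{noshort}
\mbox{without many short cycles, every critical walk of $e_k$ backtracks.}
\end{equation}

\begin{lemma}\label{short}
If the graph has many short cycles, then $m=k-1$ is even and at least four. Regulus
families exist, and they all have length $m$.
\end{lemma}
{\bf Proof.} Define $m$ to be least such that there is a family of $2m$--cycles with a free
half $[0,m]$. Then $m<k$. Indices are taken modulo $2m$. The opposite half $[m,2m]$ has the
same ends, so it is free by Lemma \ref{imm}.

Fix $[0,m-1]$. The vertex $v_m$ moves. Let $l>m$ be the first index for which $v_l$ does
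not. If $l=2m$, then $[0,m-1]$ is loose. If $l<2m$, then the arcs $[m-1,l]$ have a free
suffix, and their interior vertices move when their ends are fixed. By Lemma \ref{imm} they
form a regulus family. Its length is at least $m$ by minimality, so $l=2m-1$. We have
obtained the alternative
\begin{itemize}
\item[(i)] $[0,m-1]$ is loose, or
\item[(ii)] $[m-1,2m-1]$ forms a regulus family, and $v_{-1}$ is the only vertex outside
$[0,m-1]$ which does not move when $[0,m-1]$ is fixed.
\end{itemize}
It applies to every free half, with either orientation. If $m=2$, then (ii) is excluded, so
$[0,1]$ and $[2,3]$ are loose and Lemma \ref{glue} gives a $2k$--cycle. Thus $m\geq3$.

Fixing $[0,m-1]$ lets $v_m,\dots,v_{2m-2}$ move, and fixing $[1,m]$ lets
$v_{m+2},\dots,v_{2m}$ move. Hence $[1,m-1]$ is loose. So are its sub--arcs, because $[0,m]$
is free. Each of the two halves therefore contains loose arcs of all lengths
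$1,\dots,m-2$, and Lemma \ref{glue} shows that
\begin{equation}\label{sums}
k-m\ \mbox{ is not a sum of integers from }\ \{2,\dots,m-1\}.
\end{equation}
In particular $k-m$ is odd. If (i) held, one use of $[0,m-1]$ followed by arcs of length
$m-2$ would give a $2k$--cycle. So (ii) holds for every free half.

Applying (ii) to $[m,2m]$ shows that $[-1,m-1]$ forms a regulus family. This half is
therefore not free, but its prefix $[-1,m-2]$ is. Applying (ii) to $[0,m]$ shows that
$v_{-2}$ moves when $[-1,m-1]$ is fixed. Hence $[-2,m-2]$ is free. By iteration, the half
$[-i,m-i]$ is free exactly when $i$ is even. As $[-m,0]$ is free, $m$ is even. So $m\geq4$,
and (\ref{sums}) gives $k=m+1$.

A regulus family cannot be shorter than $m$, by minimality, and one of length $k$ would
contain a $2k$--cycle. \qed

\begin{lemma}\label{unique}
The ends of the paths in all regulus families have the same type. A general walk of length
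$m-1$ is the prefix of at most one path belonging to a regulus family.
\end{lemma}
{\bf Proof.} A regulus family is an open piece of an algebraic hypersurface in the variety
of walks of $\bar Z$, namely a component of the locus where $e_m$ is not an immersion. There
are finitely many such hypersurfaces, and the properties of a regulus family hold at their
general points. In this proof we use the whole hypersurfaces.

Suppose that a general walk $v_0,\dots,v_{m-1}$ has two prolongations, by $y$ and by $y'$.
Deform both paths with their ends fixed, so that their interior vertices are new and
distinct. Together with $y,v_{m-1},y'$ they form a cycle of length $2m+2=2k$.

Suppose that both types occur. Then a general walk $v_1,\dots,v_m$ extends to
$v_0,\dots,v_{m+1}$, where $[0,m]$ and $[1,m+1]$ are general points of two of the
hypersurfaces. The pairs $(v_1,v_m)$ fill a set of dimension $k+m-1$. Pairs joined to a
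common vertex by edges of $\bar Z$ fill a set of dimension at most $k+2$, so
$v_0\neq v_{m+1}$ in $V$. Deform $[0,m]$ and $[1,m+1]$ as before. Together with the edges
$v_0v_1$ and $v_mv_{m+1}$ they form a $2k$--cycle. \qed

We name the types so that the paths of regulus families have ends of type $Y$.

\section{Switching functions}\label{secswitch}
Let $X$ and $Y$ be non--vanishing vector fields on $Z$ tangent to the fibres over $\cX$ and
$\cY$ respectively. A {\em conormal} of a walk $v_0,\dots,v_j$ is a sequence of covectors
$p_i$ at $v_i$ such that $p_{i-1}$ and $p_i$ have the same pull--back to $Z$ at the edge
$v_{i-1}v_i$. Any one $p_i$ determines the others, and the pairs $(p_0,-p_j)$ which occur
form the annihilator of the image of $de_j$. So the conormals of a general walk of length
$j\leq k$ form a space of dimension $k-j$.

For $w\in N(v_i)$ let $\varphi_i(w)$ be the value of $p_i$ on the tangent to $N(w)$ at
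$v_i$, normalised by $X$ or $Y$. Borrowing a term from control theory, we call $\varphi_i$
the {\em switching function} at $v_i$. It vanishes at $v_{i\pm1}$, and the conormal extends
to the walk prolonged by $w$ exactly when $\varphi_j(w)=0$. If $v_i$ has type $X$, the $r$th
derivative of $\varphi_i$ along $X$ is the value of the pull--back of $p_i$ on $\ad_X^rY$,
and similarly for type $Y$. We shall use two facts, in which the zero function has zeros of
every order.
\begin{itemize}
\item[(F1)] $\varphi_i$ has a multiple zero at $v_{i+1}$ if and only if $\varphi_{i+1}$ has
a multiple zero at $v_i$. Both say that the conormal annihilates $[X,Y]$ at that edge.
\item[(F2)] The non--zero members of an $r$--dimensional space of holomorphic functions on a
connected curve vanish at a general point to the orders $0,1,\dots,r-1$, since the Wronskian
is non--zero there.
\end{itemize}
A general walk of length $k-1$ has one conormal up to scale. Its last switching function is
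not identically zero, by Lemma \ref{imm}, and we call it the {\em end function} of the walk.

\begin{lemma}\label{orders}
Assume that the graph has many short cycles. The end function of a general walk of length $m$
with ends of type $Y$ vanishes only at $v_{m-1}$, say to order $h$. For ends of type $X$ it
has at most two zeros, and they have the same order $h'$. Moreover
\[
(h,h')=(1,1),\quad(1,2)\quad\mbox{or}\quad(2,1).
\]
\end{lemma}
{\bf Proof.} A zero other than $v_{m-1}$ prolongs the walk to a general point of a critical
component with free prefix. By Lemmas \ref{crit} and \ref{short}, the arc $[1,k]$ then belongs
to a regulus family. Lemma \ref{unique} gives the statements about the number of zeros.

Let $u_0,\dots,u_m$ be a general walk with ends of type $X$, and let $h'$ be the order of the
zero at $u_{m-1}$. Suppose that there is a second zero $y$, so that $u_1,\dots,u_m,y$ lies in a
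regulus family. To find the general order at $y$ we can take $u_0$ close to $u_2$. The family
then contains a path from $u_1$ to $y$ whose second vertex is $u_0$. Deleting $u_1$ from this
path and appending $u_m$ gives a second walk from $u_0$ to $u_m$, with penultimate vertex $y$.
It is free, since the suffix of a regulus family is free and $u_m$ can be varied in $N(y)$. Two
free walks with the same ends have the same image of $de_m$, and hence the same end function.
So the order at $y$ is also $h'$.

{\em Suppose that $h\geq2$.} Let $\eta$ be the conormal of a general walk with ends of type
$Y$. By (F1), $\varphi_{m-1}$ has a multiple zero at the general point $v_m$. The conormals of
the prefix form a plane, so $\varphi_{m-1}\equiv0$ by (F2). Reversing the walk gives
$\varphi_1\equiv0$, so $\eta$ remains a conormal when $v_0$ is changed arbitrarily. Therefore a
general path $v_0,\dots,v_m$ in a regulus family $R$, whose suffix is general, has a conormal
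$\eta$ for which $\varphi_{m-1}\equiv0$ and $\varphi_m$ has a zero of order exactly $h$ at
$v_{m-1}$.

Fix $v_0$. The other ends of the paths in $R$ form a submanifold $S\subset\cY$ of dimension
$m-2$, and so of codimension three. The covectors at $v_m$ which annihilate $TS$ include that of
$\eta$. Their switching functions form a space of dimension at most three, and $v_{m-1}$ is a
general point of $N(v_m)$ when $v_0$ and $v_m$ are given. By (F2) we have $h=2$, and one of these
covectors has a switching function with a simple zero at $v_{m-1}$.

Every variation of the path with $v_0$ fixed is the sum of a variation in $R$ and a motion of
$v_m$ along $N(v_{m-1})$. The covector just found annihilates both, so it belongs to a conormal
$\eta'$. By (F1) the function $\varphi_{m-1}$ of $\eta'$ has a simple zero at $v_m$. Now $\eta$
and $\eta'$ span the conormals of $v_0,\dots,v_{m-1}$. So this function is, up to scale, the end
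function of a general walk $v_{-1},v_0,\dots,v_{m-1}$. Thus $h'=1$.

{\em Suppose that $h=1$ and $h'\geq3$.} Let $\zeta$ be the conormal of a general walk
$u_0,\dots,u_m$ with ends of type $X$. As above $\varphi_{m-1}\equiv0$, so $\zeta$ remains a
conormal for every $u_m\in N(u_{m-1})$. The switching function at $u_m$ vanishes to order at
least three at $u_{m-1}$ for general $u_m$, and hence also for $u_m=u_{m-2}$. The conormals of
$u_0,\dots,u_{m-2}$ form a three--dimensional space, so $\varphi_{m-2}\equiv0$ by (F2).

Consider the space of all conormals of $u_0,\dots,u_{m-2}$ with $\varphi_{m-2}\equiv0$. If it had
dimension two or more, a non--zero element would extend to a general walk
$u_{-1},\dots,u_{m-1}$, and (F1) would give $h\geq2$. So it is spanned by $\zeta$, which
therefore does not depend on $u_{m-1}$ and $u_m$. Reversing the walk, we find that the end
function does not depend on $u_0$ and $u_1$, up to scale. But on an open set of walks it has a
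second zero $y$, and the suffix $u_2,\dots,u_m,y$ is free. So $y$ moves when $u_2,\dots,u_m$ are
fixed, which is a contradiction. \qed

For Wenger's graph with $k=5$, a walk along two lines with directions $\theta_0,\theta_1$ has end
function $(\theta-\theta_0)^2(\theta-\theta_1)^2$, and $(h,h')=(1,2)$.

\section{The symbol algebra}\label{secsymbol}
Put $n=k+1=\dim Z$. Let $A_i\in\{X,Y\}$ be the vector field corresponding to the type of $v_i$.
The edges of a walk satisfy $z_{i+1}=\exp(t_iA_i)z_i$, and backtracking at $v_i$ means $t_i=0$.
Pulling the vectors $A_i$ back to the first edge $z$ by these flows gives vectors with Taylor
series
\begin{equation}\label{xi}
\xi_0=A_0,\qquad\xi_1=A_1,\qquad
\xi_i=e^{t_1\ad A_1}\cdots e^{t_{i-1}\ad A_{i-1}}A_i .
\end{equation}
Conormals correspond to the covectors at $z$ which annihilate all the $\xi_i$. So the critical
set of $e_k$ is the zero set of $J(z,t)=\det(\xi_0,\dots,\xi_k)$, and the end function is $J$
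regarded as a function of $t_{k-1}$. As $J\not\equiv0$, the brackets of $X$ and $Y$ span the
tangent space at a general $z$.

We use a weighted form of Tanaka's symbol \cite{Ta}. Give $X$ and $Y$ the weights $n+1$ and $n+2$,
and let $F^w$ be spanned by the brackets of weight at most $w$. Near a general $z$ these
distributions have constant rank, and
\[
\g=\bigoplus_wF^w_z/F^{w-1}_z
\]
is an $n$--dimensional nilpotent Lie algebra generated by $X$ and $Y$. This is the {\em symbol}.
Brackets of length $n$ vanish in $\g$, and the weight of a shorter bracket determines its degrees
in $X$ and in $Y$. So $\g$ is graded by both degrees.

Let $G$ be the simply connected group of $\g$. The {\em model} is the bipartite graph with edge
set $G$ and vertex sets $G/\exp\C X$ and $G/\exp\C Y$. We do not claim that it has no
$2k$--cycles. Conormals, switching functions, (F1) and (\ref{xi}) all make sense in the model.
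Let $J_0(t)$ be its determinant. Multiply each $t_i$ by $\varepsilon^{w_i}$, where $w_i$ is the
weight of $A_i$, and expand (\ref{xi}) in a basis adapted to the filtration. For a suitable
integer $c$ this gives
\begin{equation}\label{limit}
\varepsilon^{-c}J(z,\varepsilon^{w_1}t_1,\dots,\varepsilon^{w_{k-1}}t_{k-1})
\longrightarrow J_0(t)\qquad(\varepsilon\to0),
\end{equation}
uniformly on compact sets.

Let $a,b\geq1$ be the largest integers for which $\ad_X^aY\neq0$ and $\ad_Y^bX\neq0$ in $\g$. The
switching functions of the model are polynomials of degree at most $a$ at vertices of type $X$,
and at most $b$ at vertices of type $Y$. The next proof is the accessibility argument of Krener
\cite{Kr}.

\begin{lemma}\label{krener}
In an $r$--dimensional nilpotent Lie algebra generated by $X$ and $Y$, $r\geq2$, any $r$
consecutive vectors {\em(\ref{xi})} form a basis for general $t$. In the model, the end function
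of a general walk has degree exactly $a$ or $b$, according to the type of its last vertex.
\end{lemma}
{\bf Proof.} Let $P$ be a connected subgroup containing $\exp\C A_j$. Let $O_i\subset G/P$ be the
Zariski closure of the set of cosets
\[
\exp(t_{j-i}A_{j-i})\cdots\exp(t_{j-1}A_{j-1})P .
\]
These irreducible varieties increase with $i$, and $O_i$ is invariant under $\exp\C A_{j-i}$. If
$O_{i+1}=O_i$, then $O_i$ is invariant under $G$. Hence $\dim O_j=\min(j,\dim G/P)$. The tangent
space to $O_j$ at a general point is spanned by $\xi_0,\dots,\xi_{j-1}$, transported to the last
edge and taken modulo the Lie algebra of $P$.

Taking $P=\exp\C A_j$ proves the first statement. For the second, let $j=k-1$, and say $A_j=X$.
Take for $P$ the two--dimensional abelian group generated by $X$ and $\ad_X^aY$. Then
$\dim G/P=j$, so the conormal does not annihilate $\ad_X^aY$ at the last edge. \qed

In particular $J_0\not\equiv0$, and Hurwitz's theorem applies to (\ref{limit}). We shall also need
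\begin{theo}[Gabber--Kac \cite{GK}, {\cite[Theorem 9.11]{Kac}}]\label{gk}
The Lie algebra $\n(a,b)$ with generators $X,Y$ and relations
$\ad_X^{a+1}Y=\ad_Y^{b+1}X=0$ is the positive part of the rank two Kac--Moody algebra whose Cartan
matrix has off--diagonal entries $-a$ and $-b$.
\end{theo}
The symbol is a quotient of $\n(a,b)$. For $ab=1,2,3$ the latter is the positive part of
$A_2,B_2,G_2$, of dimension $3,4,6$.

\begin{lemma}\label{reduction}
Either $\g$ is one of the algebras listed in Theorem {\em\ref{symbol}}, or $m=n-2$ is even,
$m\geq4$, and one of the following holds in the model.
\begin{itemize}
\item[(I)] $(a,b)=(2,2)$, and the end function of a general walk with ends of type $Y$ has a double
zero at $v_{m-1}$.
\item[(II)] $(a,b)=(4,1)$, $n\geq8$, and the end function of a general walk with ends of type $X$
is the square of a polynomial of degree two.
\end{itemize}
\end{lemma}
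{\bf Proof.} The quotient of $\g$ by the elements of degree at least two in $Y$ is $\fl_a$.

Assume that the graph has many short cycles. Apply Hurwitz's theorem to (\ref{limit}) in the
variable $t_{k-1}$, with the other variables and $\varepsilon$ general. Lemmas \ref{orders} and
\ref{krener} give $b\leq h$ and $a\leq2h'$. If $ab\leq3$, then $n\geq6$ forces $\g$ to be the
positive part of $G_2$. Otherwise $(a,b)=(2,2)$ and $h=2$, which gives (I), or $(a,b)=(4,1)$ and
$h'=2$. In the last case all zeros of the limit have even order, so either (II) holds, or $n=6$
and $\g=\fl_4$.

Now assume that the graph does not have many short cycles. By (\ref{noshort}) and Hurwitz's
theorem, $\xi_0,\dots,\xi_k$ form a basis of $\g$ whenever all $t_i\neq0$. They therefore span
every quotient of $\g$.

If $a,b\geq2$, then $\g$ maps onto the free three--step algebra on two generators, of dimension
five. Take all $t_i=1$. Then $\xi_{i+2}=e^{\ad L}\xi_i$, where $e^L=e^{A_1}e^{A_2}$, so all the
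$\xi_i$ lie in the span of $\xi_0$, $\xi_1$ and the image of $\ad L$. In the quotient, $\ad L$
annihilates $L$ and the two--dimensional centre. So this span has dimension at most four, which is
a contradiction. After interchanging $X$ and $Y$ if necessary, we have $b=1$.

Take $A_0=Y$, and let the parameters at the vertices of type $X$ be alternately $1$ and $-1$. In
$\fl_a$ all the $\xi_i$ then lie in the span of $X$, $Y_0$, $Y_1$, $e^{\ad X}Y_0$ and
$e^{\ad X}Y_1$. Hence $a\leq3$. The only quotient of $\n(a,1)$ which maps onto $\fl_a$ and is not
on our list is $\fl_3$. It has $k=4$, and is excluded because $\xi_4=\xi_0$ for the walk just
chosen. \qed

\section{The two affine cases}\label{secaffine}
In both remaining cases $\n(a,b)$ is the positive part of an affine algebra. We shall use its
realisation by matrix polynomials in a variable $\tau$ \cite[Theorems 7.4 and 8.3]{Kac}. Write
$\n=\n(a,b)$ and $\g=\n/I$, and regard conormals as linear forms on $\n$ which vanish on $I$. All
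walks in this Section are general walks of length $m=n-2$ in the model.

\begin{lemma}\label{caseI}
Case {\em(I)} does not occur.
\end{lemma}
{\bf Proof.} Let $e,f$ be the standard generators of $\mathfrak{sl}_2$. Then
$\n=\C e\oplus\tau\,\mathfrak{sl}_2[\tau]$, with $Y=e$ and $X=\tau f$, and
\[
\ad_Y^2X=-2\tau Y,\qquad\ad_X^2Y=-2\tau X .
\]
Multiplication by $\tau$ commutes with the adjoint action. So if $\eta$ is the conormal of a walk
with ends of type $Y$, the quadratic coefficient of $\varphi_i$ is $-\eta(\tau\xi_i)$.

By (I) and (F1), $\varphi_{m-1}$ has a double zero at $v_m$. It also vanishes at $v_{m-2}$ and has
degree at most two, so it is zero. Repeating this argument gives $\varphi_i\equiv0$ for
$1\leq i\leq m-1$. Thus the form $\tilde\eta(x)=\eta(\tau x)$ annihilates the $n-3$ vectors
$\xi_1,\dots,\xi_{m-1}$.

This form is defined on the quotient of $\n$ by the ideal $\{x:\tau x\in I\}$. Multiplication by
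$\tau$ identifies the quotient with the part of $\g$ of total degree at least three, which has
dimension $n-3$. So $\tilde\eta=0$ by Lemma \ref{krener}. But $\tilde\eta(\xi_m)\neq0$, as the end
function has degree two. \qed

Let us turn to (II). Let $\fs_j$ consist of the traceless symmetric $3\times3$ matrices if $j$ is
odd, and of the skew--symmetric ones if $j$ is even. Then
\[
\n=\C X\oplus\bigoplus_{j\geq1}\tau^j\fs_j,\qquad Y=\tau\Gamma(0),\qquad
\Gamma(\theta)=\gamma(\theta)\gamma(\theta)^T,\qquad\gamma(\theta)=e^{\theta X}\gamma(0).
\]
Here $X\neq0$ is a nilpotent skew--symmetric matrix, and $\gamma(0)$ is a null vector outside its
kernel. The vectors $\gamma(\theta)$ are null, and no two of them with different $\theta$ are
orthogonal.

Identify the vertices of type $X$ with the elements $g$ of the normal subgroup of $G$ generated by
$\exp\C Y$. The neighbours of $g$ are labelled by $\theta\in\C$, and two steps of a walk lead from
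$g$ to $g\exp(s\tau\Gamma(\theta))$. We call $\theta$ the direction and $s$ the length of this
double step. After left translation, a covector at $g$ sends $x\in\n$ to the constant term of
$u\,\mathrm{tr}(M(u)x)$, where $u=\tau^{-1}$ and
\[
M(u)=M_0+M_1u+M_2u^2+\dots,\qquad M_j\in\fs_{j+1},
\]
is a matrix polynomial. Note that $M(-u)^T=M(u)$. The switching function is the quartic
$\gamma(\theta)^TM_0\gamma(\theta)$, which determines $M_0$. It has a multiple zero at $\theta$
exactly when $\gamma(\theta)$ is an eigenvector of $M_0$.

Consider the conormal of a walk with ends of type $X$. At a vertex of type $Y$ its switching
function has two zeros and degree at most one, so it vanishes. By (F1), $\gamma(\theta)$ is an
eigenvector of $M_0$ whenever $\theta$ is the direction of a double step of the walk. Writing
$\Gamma=\Gamma(\theta)$, we then have $[M_0,\Gamma]=\Gamma M_0\Gamma=\Gamma M_1\Gamma=0$. So
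\begin{equation}\label{conj}
M'=(1-s\tau\Gamma)M(1+s\tau\Gamma)
\end{equation}
is again a polynomial in $u$, and it represents the conormal after the double step. Its constant
term is
\begin{equation}\label{const}
M_0'=M_0+s[M_1,\Gamma]-s^2(\gamma^TM_2\gamma)\Gamma .
\end{equation}
By (\ref{conj}) the characteristic polynomial of $M(u)$ is constant along the walk, as in the
discrete systems of Moser and Veselov \cite{MV}.

\begin{lemma}\label{caseII}
Case {\em(II)} does not occur.
\end{lemma}
{\bf Proof.} The end function has either one quadruple zero or two double zeros.

{\em One quadruple zero.} At each end of the walk, $M_0$ is a multiple of $\Gamma(\theta)$, where
$\theta$ is the adjacent direction. Hence $M_0$ is nilpotent all along the walk. At the interior
vertices $v_2,v_4,\dots,v_{m-2}$ it annihilates two independent null vectors, which span a
non--degenerate plane. Being symmetric and traceless, it is zero there.

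In particular the covector at $v_{m-2}$ extends to a conormal for every choice of the last double
step. By (\ref{const}), $[M_1,\Gamma(\theta)]$ is then a multiple of $\Gamma(\theta)$ for general
$\theta$. This says that $\gamma(\theta)$ is an eigenvector of $M_1$, so $M_1=0$ at $v_{m-2}$. The
characteristic polynomial of $M/u$ now shows that $M_1$ is nilpotent at every interior vertex of
type $X$. Applying (\ref{const}) to the two double steps of the walk from such a vertex shows that
$M_1$ has two independent eigenvectors. A non--zero nilpotent element of $\mathfrak{so}_3$ has only
one eigenline, so $M_1=0$. Then (\ref{const}) also gives $\gamma^TM_2\gamma=0$ on each double step
between interior vertices.

Let $\zeta$ be the conormal, and put $\tilde\zeta(x)=\zeta(\tau^2x)$. The last two equations say
that $\tilde\zeta$ annihilates the $n-5$ vectors $\xi_2,\dots,\xi_{m-2}$. It is defined on the
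quotient of $\n$ by the ideal $\{x:\tau^2x\in I\}$. This quotient embeds in the part of $\g$ of
degree at least two in $Y$, which has dimension $n-6$. So $\tilde\zeta=0$ by Lemma \ref{krener} (or
trivially, if the quotient has dimension less than two). Thus $M=0$ at $v_2$, which is a
contradiction.

{\em Two double zeros $\theta_0,\theta_1$.} The eigenvectors $\gamma(\theta_0)$ and
$\gamma(\theta_1)$ of $M_0$ are not orthogonal. So $M_0$ acts as a scalar $\mu$ on the plane $U$
which they span, and as $-2\mu$ on $U^\perp$, where $\mu\neq0$.

Let ${\cal S}$ be the irreducible cone swept out by the polynomials $M$ at the last vertex of a
general walk. The walks with a given last vertex depend on $m/2$ directions and $m/2$ lengths. The
matrix $M_0$ is non--zero all along the walk, and each direction is a zero of its quartic. So $M$
up to scale and the lengths determine the directions, up to finitely many choices. Therefore
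\begin{equation}\label{lower}
\dim{\cal S}\geq\frac m2+1=\frac n2 .
\end{equation}

The ends of the walks from a fixed $v_0$ form a hypersurface. Near a general point its conormal
bundle is a Lagrangian submanifold of the cotangent bundle. For $i=0,1$ it lies in the hypersurface
on which the quartic has a double zero near $\theta_i$, so it is a union of characteristics of that
hypersurface. We can take the critical value of the quartic as a defining function. Its Hamiltonian
vector field is that of $\gamma(\theta)^TM_0\gamma(\theta)$ with $\theta$ frozen at $\theta_i$. The
flow of the latter is (\ref{conj}), and keeps $\theta_i$ a double zero. Hence for small $s$ the
transformation (\ref{conj}) preserves ${\cal S}$ for {\em both} $\Gamma=\Gamma(\theta_0)$ and
$\Gamma=\Gamma(\theta_1)$.

Over $\C[[u]]$ the matrix $M$ has a simple eigenvalue $-2\lambda(u)$ with $\lambda(0)=\mu$. Let
$\Pi(u)$ be the spectral projector for the other two eigenvalues, and put $Q=(M-\lambda)\Pi$. This
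matrix is traceless. Suppose that it is non--zero for general $M\in{\cal S}$, with leading term
$u^rQ_r$. Under (\ref{conj}) it is conjugated in the same way as $M$, and it must remain divisible
by $u^r$. The coefficient of $su^{r-1}$ gives
\[
[Q_r,\Gamma(\theta_0)]=[Q_r,\Gamma(\theta_1)]=0 .
\]
Since $Q=\Pi Q\Pi$, the matrix $Q_r$ is a traceless endomorphism of $U$, extended by zero. The
matrices $\Gamma(\theta_0)$ and $\Gamma(\theta_1)$ generate $\mathrm{End}\,U$, so $Q_r=0$. It follows
that $Q=0$, that is, $M-\lambda$ has rank one.

The series $\lambda$ is thus a repeated root of the characteristic polynomial. So it is rational,
and being integral over $\C[u]$ it is a polynomial. From $M(-u)^T=M(u)$ we see that $\lambda$ is
even, and that
\[
M(u)-\lambda(u)=c(u)\,p(u)p(-u)^T,
\]
where $p$ is a polynomial vector with coprime entries and $c$ is an even polynomial. The matrix $M$
is the traceless part of the right--hand side. Let $p$ have degree $\alpha$ and leading coefficient
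$p_\alpha$, let $c$ have degree $2\beta$, and put $L=\alpha+\beta$. Let $\delta\leq2$ be the degree
of $p_\alpha^T\gamma(\theta)$ in $\theta$. These numbers are constant for general $M\in{\cal S}$.
Counting the coefficients of $p$ and $c$, less one for scaling, gives
\[
\dim{\cal S}\leq(3\alpha+\delta+1)+\beta\leq3L+\delta+1 .
\]
Together with (\ref{lower}) this yields
\begin{equation}\label{upper}
n\leq6L+2\delta+2 .
\end{equation}
As $n\geq8$, we have $L\geq1$.

On the other hand, the value of the conormal on $\tau^{2L+1}\Gamma(\theta)$ is a non--zero multiple
of $(p_\alpha^T\gamma(\theta))^2$, which has degree $2\delta$. So the part of $\g$ of degree $2L+1$
in $Y$ has dimension at least $2\delta+1$. We show in the Appendix that, when this part is
non--zero, the parts of lower degree have total dimension at least $8L$. Hence
$n\geq8L+2\delta+1$, which contradicts (\ref{upper}). \qed

\noindent
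{\bf Proof of Theorems \ref{main} and \ref{symbol}.} The inequality (\ref{bound}) was obtained after
Lemma \ref{imm}. If equality holds, Lemmas \ref{reduction}, \ref{caseI} and \ref{caseII} show that
$\g$ is $\fl_1$, $\fl_2$, $\fl_4$ or the positive part of $G_2$. So $k+1=\dim\g$ is $3$, $4$ or $6$.
The graphs of Section \ref{example} give equality in these three cases. \qed

\section{From algebraic graphs to finite graphs}\label{secfinite}
{\bf Proof of Theorem \ref{finite}.} For graphs of bounded complexity, dimension and the absence of
$2k$--cycles are first order conditions on the coefficients. So Theorem \ref{main}, restricted to any
given complexity, also holds over algebraically closed fields of sufficiently large characteristic.

If an irreducible component of the closure of $V$ is not defined over $\F_q$, its $\F_q$--points lie
in its intersection with its Frobenius conjugate, which has smaller dimension. Passing to such
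intersections repeatedly, we obtain a constructible set $V'\subset V$ with the same $\F_q$--points,
all of whose components are defined over $\F_q$. Its complexity is bounded in terms of $D$. Let $E'$
be the set of edges within $V'$.

If $\dim V'\leq0$, then $\nu$ is bounded and there is nothing to prove. Otherwise
$k\dim E'\leq(k+1)\dim V'-1$. The Lang--Weil estimate \cite{LW} says that a geometrically irreducible
variety of dimension $r$ and bounded complexity has $q^r+O(q^{r-1/2})$ points over $\F_q$. Hence
$\nu\geq\frac12q^{\dim V'}$ if $p_0$ is large, while the number of edges is $O(q^{\dim E'})$. Since
$\dim V'\leq D$, the bound follows.

Finally, let the graph be defined by integer polynomials. If it had a $2k$--cycle over
$\overline{\mathbb Q}$, the vertices would lie in a number field. Reduction would give a $2k$--cycle
over $\F_p$ for all but finitely many of the primes which split completely in that field, and these
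primes have positive density. So there is no such cycle over $\overline{\mathbb Q}$, and therefore none
over $\overline{\F}_p$ for large $p$. The first part now applies. \qed

\section*{Appendix}
{\bf Graded quotients of $\n(4,1)$.} Let $\tau^jI_j$, where $I_j\subset\fs_j$, be the part of $I$ of
degree $j\geq1$ in $Y$. Assume that $I_{2L+1}\neq\fs_{2L+1}$ with $L\geq1$.

Let $w$ span the kernel of the matrix $X$, and let
$\mathfrak b=\{wy^T-yw^T:y\in\C^3\}$ be the Borel subalgebra of $\mathfrak{so}_3$ containing $X$. The
operator $\ad X$ preserves $I_j$, and acts on $\fs_j$ as a single Jordan block. So a non--zero $I_j$
contains $ww^T$ if $j$ is odd, and contains $X$ if $j$ is even. If $j$ is even and $\dim I_j\geq2$,
then $I_j\supset\mathfrak b$. We have $[I_j,\fs_1]\subset I_{j+1}$, and
\[
[\fs_j,\fs_1]=\fs_{j+1},\qquad[ww^T,\fs_1]=\mathfrak b,\qquad
[\mathfrak b,\fs_1]=\fs_1,\qquad[X,\fs_1]\neq0 .
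\]
The second relation holds because $[ww^T,S]=w(Sw)^T-(Sw)w^T$, and $Sw$ takes all values in $\C^3$. The
third holds because $[X,\fs_1]$ has codimension one, and the lowest weight of $\fs_1$ is not zero.

It follows that $I_j\neq\fs_j$ for all $j\leq2L+1$. Hence $\dim I_j\leq1$ for even $j\leq2L$. Hence
$I_j=0$ for odd $j\leq2L-1$, and finally $I_j=0$ for even $j\leq2L-2$. The parts of $\g$ of degrees
$0,\dots,2L$ in $Y$ therefore have total dimension at least
\[
1+5L+(3L-1)=8L .
\]

\begin{thebibliography}{99}
\bibitem{Be} Benson, C. T. (1966) Minimal regular graphs of girths eight and twelve, Canad. J. Math.
{\bf 18}, 1091--1094.
\bibitem{BBK} Blagojevi\'c, P. V. M., Bukh, B. \& Karasev, R. (2013) Tur\'an numbers for
$K_{s,t}$--free graphs: topological obstructions and algebraic constructions, Israel J. Math.
{\bf 197}, 199--214.
\bibitem{BS} Bondy, J. A. \& Simonovits, M. (1974) Cycles of even length in graphs, J. Combin. Theory
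Ser. B {\bf 16}, 97--105.
\bibitem{Co} Conlon, D. (2020) Extremal numbers of cycles revisited, arXiv:2011.11064.
\bibitem{CMP} Conlon, D., Mulrenin, E. \& Pohoata, C. (2026) Two counterexamples to a conjecture about
even cycles, arXiv:2603.24515.
\bibitem{FH} Feit, W. \& Higman, G. (1964) The nonexistence of certain generalized polygons, J. Algebra
{\bf 1}, 114--131.
\bibitem{FS} F\"uredi, Z. \& Simonovits, M. (2013) The history of degenerate (bipartite) extremal graph
problems, in {\em Erd\H{o}s Centennial}, Bolyai Soc. Math. Stud. {\bf 25}, 169--264.
\bibitem{GK} Gabber, O. \& Kac, V. G. (1981) On defining relations of certain infinite-dimensional Lie
algebras, Bull. Amer. Math. Soc. {\bf 5}, 185--189.
\bibitem{Kac} Kac, V. G. (1990) {\em Infinite dimensional Lie algebras}, 3rd edition, Cambridge
University Press.
\bibitem{KT} Kramer, L. \& Tent, K. (1996) Algebraic polygons, J. Algebra {\bf 182}, 435--447.
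\bibitem{Kr} Krener, A. J. (1974) A generalization of Chow's theorem and the bang-bang theorem to
nonlinear control problems, SIAM J. Control {\bf 12}, 43--52.
\bibitem{LW} Lang, S. \& Weil, A. (1954) Number of points of varieties in finite fields, Amer. J. Math.
{\bf 76}, 819--827.
\bibitem{LUW} Lazebnik, F., Ustimenko, V. A. \& Woldar, A. J. (1995) A new series of dense graphs of high
girth, Bull. Amer. Math. Soc. {\bf 32}, 73--79.
\bibitem{LaW} Lazebnik, F. \& Wang, Y. (2025) Some families of graphs, hypergraphs and digraphs defined by
systems of equations, arXiv:2503.07915.
\bibitem{MLW} Miao, Y., Lazebnik, F. \& Wang, Y. (2026) On Terlep--Williford graphs, arXiv:2612.44249.
\bibitem{MV} Moser, J. \& Veselov, A. P. (1991) Discrete versions of some classical integrable systems and
factorization of matrix polynomials, Comm. Math. Phys. {\bf 139}, 217--243.
\bibitem{SU} Shaska, T. \& Ustimenko, V. (2009) On the homogeneous algebraic graphs of large girth and
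their applications, Linear Algebra Appl. {\bf 430}, 1826--1837.
\bibitem{Ta} Tanaka, N. (1970) On differential systems, graded Lie algebras and pseudo-groups, J. Math.
Kyoto Univ. {\bf 10}, 1--82.
\bibitem{TW} Terlep, T. A. \& Williford, J. (2012) Graphs from generalized Kac--Moody algebras, SIAM J.
Discrete Math. {\bf 26}, 1112--1120.
\bibitem{We} Wenger, R. (1991) Extremal graphs with no $C^4$'s, $C^6$'s, or $C^{10}$'s, J. Combin. Theory
Ser. B {\bf 52}, 113--116.
\end{thebibliography}
\end{document}
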